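\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Weak soliton resolution without a priori bounds]{Weak soliton resolution without a priori bounds for the focusing nonlinear Schr\"odinger equation}
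\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nonlinear Schr\"odinger equation, soliton resolution conjecture, grow-up, scattering in spacetime cones}

\begin{document}

\begin{abstract}
We study the focusing cubic Schr\"odinger equation on $\R^{3,1}$, and more generally the focusing $\dot H^{1/2}$-critical equation in dimension $d\ge3$, with arbitrary data in $H^1$. We prove that every solution either blows up in finite time, or scatters outside arbitrarily thin spacetime cones around finitely many velocities. The number of velocities is at most $C_d(\sM\sE)^{1/2}$, where $\sM$ and $\sE$ are the mass and energy. We assume no symmetry, decay or smallness, and we do not assume that a global solution stays bounded in $H^1$. This is an unconditional form, for the focusing equation, of the weak soliton resolution conjecture of Hassell, Jia and Wu. The proof also gives their conjecture for mixed nonlinearities.
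\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge3$ and $\Delta=\sum_i\partial_{x_i}^2$. This article concerns the equation
\begin{equation}\label{eq:nls}
(i\partial_t+\Delta)u=f(|u|^2)u,\qquad u(0)\in H^1(\R^d),
\end{equation}
where $f$ is real-valued and
\begin{equation}\label{eq:f}
f\in C([0,\infty))\cap C^1((0,\infty)),\qquad f(0)=0,\qquad |sf'(s)|\lesssim s^{2/(d-1)}.
\end{equation}
The case of main interest is the focusing $\dot H^{1/2}$-critical equation
\begin{equation}\label{eq:foc}
(i\partial_t+\Delta)u=-|u|^{4/(d-1)}u,
\end{equation}
which is the cubic equation when $d=3$. There is a unique maximal solution $u\in C([0,T_+);H^1)$, depending continuously on the data. If $T_+<\infty$, then
\[
K(t):=\|\nabla u(t)\|_{L^2}^2
\]
tends to infinity as $t\to T_+$ \cite{Caz}. We call $u$ \emph{global} if $T_+=\infty$. With $F(s)=\int_0^sf$, the conserved mass and energy are
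\[
\sM=\int|u|^2\,dx,\qquad \sE=\frac12\int\big(|\nabla u|^2+F(|u|^2)\big)\,dx .
\]

\subsection{Scattering in spacetime cones}
Hassell, Jia and Wu \cite{HJW} proposed studying large solutions one asymptotic velocity $x/t$ at a time. We use the following version of their notion of scattering in a cone.

\begin{definition}
A global solution \emph{scatters outside the velocities} $v_1,\dots,v_N\in\R^d$ if there is $u_+\in L^2$ such that, for every $\eps>0$,
\[
\lim_{t\to\infty}\int_{\{|x-v_nt|>\eps t\text{ for all }n\}}|u(t)-e^{it\Delta}u_+|^2\,dx=0 .
\]
\end{definition}

Their \emph{weak soliton resolution conjecture} \cite[Conjecture 1.6]{HJW} predicts that finitely many exceptional velocities always suffice. It is stated in three dimensions for nonlinearities that are defocusing at large amplitude, so that the conservation laws bound $K(t)$. For \eqref{eq:foc} the conservation laws give no such bound.

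\subsection{Main result}
We obtain a dichotomy for \eqref{eq:foc} that holds on the whole energy space.

\begin{theorem}\label{thm:main}
Let $d\ge3$, and let $u$ be the solution of \eqref{eq:foc} with any initial datum in $H^1(\R^d)$. Then either $u$ blows up in finite time, or $u$ scatters outside finitely many velocities.

More precisely, if $u$ is global, there are $u_+\in H^1$, an integer $N\ge0$, distinct $v_1,\dots,v_N\in\R^d$ and masses $M_1,\dots,M_N>0$ such that
\begin{equation}\label{eq:main}
\lim_{t\to\infty}\int g(x/t)\,|u(t)-e^{it\Delta}u_+|^2\,dx=\sum_{n=1}^NM_n\,g(v_n)
\end{equation}
for every bounded continuous $g$, and
\begin{equation}\label{eq:massid}
\sM=\|u_+\|_{L^2}^2+\sum_{n=1}^NM_n .
\end{equation}
Moreover $\sum_nM_n^{-1}\le C_d\,\sE$, and hence $N^2\le C_d\,\sM\sE$.
\end{theorem}

We shall see in Proposition~\ref{prop:avg} that global solutions of \eqref{eq:foc} obey
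\begin{equation}\label{eq:avg}
\sK:=\sup_{t\ge0}\int_t^{t+1}K(s)\,ds<\infty .
\end{equation}
This allows $K$ to be arbitrarily large at arbitrarily late times. The main work is to show that it is nevertheless enough.

\begin{theorem}\label{thm:general}
Let $f$ satisfy \eqref{eq:f}, and let $u$ be a global solution of \eqref{eq:nls} satisfying \eqref{eq:avg}. Then \eqref{eq:main} and \eqref{eq:massid} hold, with $u_+,N,v_n,M_n$ as described above, and
\begin{equation}\label{eq:count}
\sum_{n=1}^NM_n^{-1}\le C(d,f)\liminf_{t\to\infty}K(t).
\end{equation}
\end{theorem}

\begin{corollary}
The weak soliton resolution conjecture holds for the mixed nonlinearities of \cite{HJW}, for all data in $H^2(\R^3)$.
\end{corollary}

\begin{proof}
There $f\in C^1([0,\infty))$ and $f(0)=0$, and $u(t)$ is bounded in $H^1\cap L^\infty$ uniformly in time \cite[Propositions 3.1 and 3.3]{HJW}. Changing $f$ outside the range of $|u|^2$ arranges \eqref{eq:f}.
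\end{proof}

\begin{remark}
The bound on $N$ is optimal up to the constant. By \cite{CMM}, \eqref{eq:foc} has solutions asymptotic to $N$ copies of the ground state $Q$ with any distinct velocities. For small velocities, $\sM\sE$ is close to $N^2\sM(Q)\sE(Q)$.
\end{remark}

\subsection{Context: the soliton resolution conjecture}
For a focusing equation, soliton resolution predicts that a solution which does not blow up splits into radiation and solitons. Results in this direction for data of arbitrary size have assumed that $\sup_tK(t)<\infty$. To our knowledge it is open whether this holds for all global solutions of \eqref{eq:foc}, even radial ones. For the mass-critical equation it is false \cite{MR}.

That assumption enters at the first step of the usual arguments. It supplies uniform Strichartz bounds on unit time intervals, and with them profile decompositions and perturbation theory. Without it, the solution may come arbitrarily close to blowing up in one cone. Since the speed of propagation is infinite, such an event affects all other cones at once. Lemma~\ref{lem:slab} is designed to shield a region from these events, using only the time integral of $K$.

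Theorem~\ref{thm:main} does not say that $K$ is bounded. Like the weak conjecture itself, it also does not identify what travels along the rays $x=v_nt$.

\subsection{Literature review}
For the three-dimensional cubic equation, scattering below the ground state is due to Duyckaerts, Holmer and Roudenko \cite{DHR}, and the radial dynamics slightly above it to Nakanishi and Schlag \cite{NS}. On the other side of the threshold, without symmetry or finite variance, one long knew only that solutions blow up or are unbounded \cite{HR,DWZ}. Finite-time blow-up was proved very recently by Yang \cite{Yang}, and for critical regularities $0<s_c\le1/2$ in \cite{FTB}.

For bounded solutions of any size, Tao separated the radiation from a weakly bound part for the radial cubic equation \cite{Tao04}, and constructed a concentration-compact attractor for $d\ge5$ \cite{Tao07}. Related decompositions appear in \cite{LS,SW}. Two works are closest to ours. Jia \cite{Jia} used Tao's attractor to prove the analogue of \eqref{eq:main} for solutions of \eqref{eq:foc} that are bounded in $H^1$, when $d\ge5$. That paper also gives $H^1$ convergence outside the cones and bounds $N$ in terms of $\sup_tK(t)$. Hassell, Jia and Wu \cite{HJW} showed, for mixed nonlinearities in three dimensions, that smallness in $L^\infty$ outside finitely many thin cones implies scattering outside slightly wider ones.

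We borrow several ideas. Proving a Strichartz estimate in a cone, and then scattering in longitudinal slabs, is the scheme of \cite{HJW}. Studying the limiting distribution of $x/t$ follows \cite{Jia} and the $N$-body theory of Derezi\'nski \cite{Der}, and the observable in Section~\ref{sec:scat} is of Graf's type \cite{Graf}. Conservation laws for one-dimensional marginals were exploited by Planchon and Vega \cite{PV}. Section~\ref{sec:stress} uses a slope-constrained projection, familiar from sticky particle dynamics \cite{NaSa}, and a logarithmic average. These two devices were used for the blow-up problem in \cite{Yang,FTB}, and we claim no novelty for their application to the quadratic virial weight in Proposition~\ref{prop:avg}. We need a version for convex spacetime weights, with an error that is summable over dyadic times, and we prove it in full. The separate treatment of the distant and recent past in Section~\ref{sec:strich} comes from \cite{Tao04,DM}.

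\subsection{Outline of this article}
Section~\ref{sec:prelim} collects standard estimates. In Section~\ref{sec:stress} we show that the stress tensor of any solution is almost nonnegative at large scales, even for a focusing nonlinearity. In Section~\ref{sec:velocity} this yields \eqref{eq:avg} and the convergence of the distribution of mass in $x/t$. Section~\ref{sec:strich} proves a global Strichartz estimate in every conic slab of small mass, whatever happens outside it. Section~\ref{sec:scat} deduces scattering in such a slab. Section~\ref{sec:proof} identifies the exceptional velocities with the atoms of the limiting distribution and counts them.

\section{Preliminary estimates}\label{sec:prelim}

Throughout, $u\neq0$, $G(u)=f(|u|^2)u$ and $D=-i\nabla$. We fix the exponents
\begin{gather*}
p=\frac{d+3}{d-1},\qquad r=p+1,\qquad \beta=\frac d{d+1},\qquad q_0=\frac2\beta,\\
a=2r,\qquad b=pq_0'=\frac{d+3}{d+2}\,r,\qquad \gamma=\frac12\Big(\frac1r-\frac1b\Big).
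\end{gather*}
Thus $|G(u)|\lesssim|u|^p$ and $2<q_0<r<b<a$. For $d=3$ we have $r=4$, $\beta=3/4$, $q_0=8/3$, $a=8$, $b=24/5$ and $\gamma=1/48$.

\subsection{Linear estimates}
The operator $e^{it\Delta}$ maps $L^{r'}=L^{r/p}$ to $L^r$ with norm $O(|t|^{-\beta})$, and the pair $(q_0,r)$ is admissible. The Strichartz and Sobolev inequalities \cite{Caz} give
\begin{equation}\label{eq:strich}
\|e^{it\Delta}h\|_{L^a_tL^r_x}\lesssim\|h\|_{\dot H^{1/2}},\qquad
\|e^{it\Delta}h\|_{L^q_tL^r_x}\lesssim\|h\|_{H^{1/2}}\quad(q_0\le q\le a).
\end{equation}
For bounded continuous $g$, the standard asymptotic formula for free waves gives
\begin{equation}\label{eq:freevel}
e^{-it\Delta}g(x/t)e^{it\Delta}\to g(2D)\quad\text{strongly on $L^2$ as }t\to\infty .
\end{equation}

On an interval with left endpoint $t_0$, let $\cI g(t)=\int_{t_0}^t(t-s)^{-\beta}g(s)\,ds$ and $\omega(t)=(t-t_0)^\alpha$. The Stein--Weiss inequality \cite{StW} states that $\|\omega\cI g\|_{L^q}\lesssim\|\omega g\|_{L^{\tilde q}}$ if $1<\tilde q<q<\infty$, $1/\tilde q=1/q+1-\beta$ and $0\le\alpha<1-1/\tilde q$. Since $(p-1)/a=1-\beta$, H\"older's inequality gives, for $\varphi\ge0$,
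\begin{equation}\label{eq:SW}
\|\omega\,\cI(\varphi^p)\|_{L^q}\lesssim\|\varphi\|_{L^a}^{p-1}\|\omega\varphi\|_{L^q},\qquad q\in\{a,b\},\quad\alpha\in\{0,\gamma\}.
\end{equation}

\subsection{Weak limit}
Define measures $\mu_t$ on $\R^d$ by $\int g\,d\mu_t=\int g(x/t)|u(t)|^2\,dx$.

\begin{lemma}\label{lem:weak}
Let $u$ be global and satisfy \eqref{eq:avg}. Then:
\begin{itemize}
\item[(i)] $e^{-it\Delta}u(t)$ converges weakly in $L^2$ to some $u_+\in H^1$;
\item[(ii)] $\|e^{i(t-t_0)\Delta}u(t_0)-e^{it\Delta}u(0)\|_{L^r}\lesssim(t-t_0)^{-1/r}$ for $t_0\ge0$ and $t\ge t_0+1$;
\item[(iii)] the family $(\mu_t)_{t\ge1}$ is tight.
\end{itemize}
\end{lemma}

\begin{proof}
Let $1/r_1=(d-3)/(2d+2)$, so that $1/r$ is the midpoint of $1/2$ and $1/r_1$. The free flow maps $L^{r_1'}$ to $L^{r_1}$ with norm $O(|t|^{-2\beta})$, and $2\beta-1=2/r$. We have $2\le pr_1'\le r$, and the Gagliardo--Nirenberg inequality gives
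\[
\|G(u)\|_{L^{r_1'}}\lesssim\|\nabla u\|_{L^2}^{4d/(d^2-1)}\lesssim1+K.
\]
For Schwartz $h$, the derivative of $\ang{u(t),e^{it\Delta}h}$ is therefore $O(t^{-2\beta}(1+K))$. This is integrable by \eqref{eq:avg}, so the weak limit exists. It lies in $H^1$ because $\liminf K<\infty$.

The difference in (ii) equals $-i\int_0^{t_0}e^{i(t-s)\Delta}G(u)\,ds$, which is $O((t-t_0)^{-2/r})$ in $L^{r_1}$. It is also bounded in $L^2$, and (ii) follows by interpolation.

For (iii), fix $t,R\ge1$ and integrate the local conservation of mass over $[0,t]$ against a spatial cutoff at radius $Rt$. This gives
\[
\mu_t(\{|y|\ge2R\})\le\int_{|x|\ge R}|u(0)|^2\,dx+\frac C{Rt}\int_0^tK^{1/2}\,ds,
\]
and the last term is $O(1/R)$.
\end{proof}

\subsection{Longitudinal conservation laws}
Fix a unit vector $e$ and write $x=(z,x')$, with $z=x\cdot e$ and $x'\in e^\perp$. Define functions of $(t,z)$ by
\begin{gather*}
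\rho=\int|u|^2dx',\qquad j=2\operatorname{Im}\int\bar u\,\partial_zu\,dx',\qquad k=\int|\partial_zu|^2dx',\\
P=2\int\big(F(|u|^2)-|u|^2f(|u|^2)\big)\,dx'.
\end{gather*}
These functions and $\rho_z$ are continuous in time with values in $L^1(\R)$. The local conservation laws for mass and momentum read, in the sense of distributions,
\begin{equation}\label{eq:cons}
\rho_t+j_z=0,\qquad j_t+\sigma_z=0,\qquad \sigma:=4k-P-\rho_{zz}.
\end{equation}
The Cauchy--Schwarz inequality and the Gagliardo--Nirenberg inequality in $\R^{d-1}$ give
\begin{equation}\label{eq:slice}
j^2+\rho_z^2\le4k\rho,\qquad |P|\lesssim\int|u|^r\,dx'\lesssim\rho^{2/(d-1)}\int|\nabla u|^2\,dx'.
\end{equation}
If $\Psi(t,z)$ is smooth, and its first and second derivatives and $\Psi_{zzz}$ are bounded, then \eqref{eq:cons} implies
\begin{equation}\label{eq:S}
\frac d{dt}\int(\Psi_t\rho+\Psi_zj)\,dz=S_\Psi:=\int\big(\Psi_{tt}\rho+2\Psi_{tz}j+\Psi_{zz}(4k-P)+\Psi_{zzz}\rho_z\big)\,dz .
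\end{equation}
An important case is $\Psi=tH(y)$ with $y=z/t$. Setting $J=2D_z-y$ and
\[
\cA_H(t)=\int\big((H(y)-yH'(y))\rho+H'(y)j\big)\,dz,
\]
we obtain
\begin{equation}\label{eq:AH}
\cA_H'=\frac1t\int H''(y)|Ju|^2\,dx-\frac1t\int H''(y)P\,dz+\frac1{t^2}\int H'''(y)\rho_z\,dz .
\end{equation}

\section{Positivity of the stress at large scales}\label{sec:stress}

\begin{proposition}\label{prop:stress}
Let $u\in C(I;H^1)$ solve \eqref{eq:nls} on a compact interval $I$, and let $L\ge1$. Let $\Psi$ be smooth and convex on $I\times\R$, with bounded first derivatives and with second derivatives bounded by $A$. Suppose that $\Psi_{zz}>0$ and $|\Psi_{zzz}|\le e^{-2L}\Psi_{zz}$. Then for every smooth $\eta\ge0$ supported in $I$,
\begin{equation}\label{eq:stress}
\int\eta S_\Psi\,dt\ge-CA\int\Big(L^{-2}\eta\,(1+K)+e^{2L}|\eta'|(1+K)^{1/2}\Big)\,dt,
\end{equation}
where $C$ depends only on $d$, $f$ and an upper bound for $\sM$.
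\end{proposition}

The idea is to collapse each dense part of $\rho$ to a point before evaluating $\Psi$. The forces inside those parts then drop out, and $P$ is seen only where $\rho$ is small.

\begin{proof}
\emph{Step 1: regularization.} By continuous dependence and the persistence of finite variance \cite{Caz}, we may assume that $|x|u\in C(I;L^2)$. Convolve $\rho,j,k,P$ in $z$ with $(\pi\eps\cosh(z/\eps))^{-1}$, keeping the same names. This changes $S_\Psi$ by $o(1)$ as $\eps\to0$, uniformly on $I$. It preserves \eqref{eq:cons} and \eqref{eq:S}. It also preserves the first inequality in \eqref{eq:slice}, which defines a convex cone. As $\eps\to0$, $\rho$ converges uniformly and $P$ converges in $C(I;L^1)$. So for small $\eps$, \eqref{eq:slice} gives
\begin{equation}\label{eq:lowdens}
\int_{\{\rho\le e^{-L}\}}|P|\,dz\lesssim L^{-2}(1+K),\qquad \int|\partial_z\sqrt\rho|^2\,dz\le K .
\end{equation}

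Now $\rho>0$. Let $X(t,\cdot):(0,\sM)\to\R$ be the inverse of $z\mapsto m=\int_{-\infty}^z\rho$. We pass freely between the variables $m$ and $z=X(t,m)$. The function $X$ is $C^2$, and is smooth and integrable in $m$. By \eqref{eq:cons},
\[
X_m=1/\rho,\qquad X_t=j/\rho,\qquad X_{tt}=-\Pi_z/\rho,\qquad \Pi:=\sigma-j^2/\rho .
\]
The derivatives of the mollifier are bounded by multiples of itself. Hence $|\rho_z|\le C_\eps\rho$, $|j_z|\le C_\eps(k\rho)^{1/2}$ and $|(j^2/\rho)_z|\le C_\eps k$. It follows that $\Pi\in C(I;W^{1,1})$. So the norms $\|X_t\|_{L^1(dm)}=\|j\|_{L^1(dz)}$ and $\|X_{tt}\|_{L^1(dm)}=\|\Pi_z\|_{L^1(dz)}$ are continuous in $t$. Since $X_t$ and $X_{tt}$ are also pointwise continuous, $X\in C^2(I;L^1(dm))$.

\emph{Step 2: the projection.} Fix $t$ and $\lambda>0$. Put $Z=X-\lambda m$ and $U(m)=\int_0^mZ$. Let $\check U$ be the convex envelope of $U$ on $[0,\sM]$, and let $Y=Y_\lambda=\check U'$.

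The function $Y$ is nondecreasing. It equals $Z$ at interior points of $[0,\sM]$ belonging to the contact set $\{U=\check U\}$, and it is constant on each complementary interval. Its increment over a compact subinterval of $(0,\sM)$ is thus the increment of $Z$ between the first and last contact points there, or zero if there are none. In particular $Y$ is locally Lipschitz, and $Y'=Z'$ almost everywhere on the contact set.

If $m$ lies in a complementary interval $(m_1,m_2)$, then $Y(m)$ is at most the mean of $Z$ over $(m_1,m)$ and at least its mean over $(m,m_2)$. Since $X$ is increasing, we have everywhere
\begin{equation}\label{eq:XY}
0\le X-Y\le\lambda\sM .
\end{equation}
Also, $U-\check U$ vanishes at $0$ and $\sM$. So for bounded, continuous, nondecreasing $\phi$,
\begin{equation}\label{eq:proj}
\int\phi\,(Y-Z)\,dm=\int(U-\check U)\,d\phi\ge0,
\end{equation}
with equality if $\phi$ is a function of $Y$.

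A point $m\in(0,\sM)$ is a contact point exactly when $U$ lies above its tangent at $m$. This means that $\lambda\le\Lambda(m)$, where
\[
\Lambda(m)=\min_{0\le m'\le\sM}\Theta(m,m'),\qquad \Theta(m,m')=\frac2{(m'-m)^2}\int_m^{m'}(X(n)-X(m))\,dn .
\]
Near the diagonal $\Theta(m,m')=2\int_0^1(1-s)X_m(m+s(m'-m))\,ds$ is smooth, and $\Theta(m,m)=1/\rho$. Thus $0<\Lambda\le1/\rho$, and
\begin{equation}\label{eq:Yz}
\partial_zY=(1-\lambda\rho)\one_{\{\lambda\le\Lambda\}}\in[0,1]\quad\text{a.e.}
\end{equation}

\emph{Step 3: regularity of $\Lambda$.} We claim that
\begin{equation}\label{eq:Lambda}
\int\rho\,|\partial_z\log\Lambda|^2\,dz\lesssim K .
\end{equation}
Off the diagonal, $\partial_m\Theta=2(\Theta-X_m(m))/(m'-m)$. This is locally bounded in $m$, uniformly in $m'$, so $\Lambda$ is locally Lipschitz. At a point of differentiability, $\Lambda'(m)=\partial_m\Theta(m,m')$ for any minimizer $m'$.

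If $m'=m$, then $0=\partial_{m'}\Theta=X_{mm}/3$, and so $\Lambda'=2X_{mm}/3=0$. Otherwise, setting $\ell=\Lambda|m'-m|$, we have
\[
|\partial_z\log\Lambda|=2(1-\rho\Lambda)/\ell .
\]
There is a point $z'$ with $|z'-z|\le\ell$ and $\rho(z')\ge1/\Lambda(m)$. For if not, then $|X(n)-X(m)|>\Lambda(m)|n-m|$ for all $n$ strictly between $m$ and $m'$, which would give $\Theta(m,m')>\Lambda(m)$. Let $g^*$ be the uncentred maximal function of $\partial_z\sqrt\rho$. It follows that $\Lambda^{-1/2}-\rho^{1/2}\le\ell g^*$ at $z$, and hence
\[
1-\rho\Lambda\le2\big(1-(\rho\Lambda)^{1/2}\big)\le2\Lambda^{1/2}\ell g^* .
\]
Therefore $\rho^{1/2}|\partial_z\log\Lambda|\le4g^*$. The maximal theorem and \eqref{eq:lowdens} prove \eqref{eq:Lambda}.

\emph{Step 4: convexity in time.} Let $\phi=\Psi_z(t,Y)$, which is bounded and nondecreasing in $m$, and set
\[
\Phi(t)=\int\Psi(t,Y)\,dm,\qquad B(t)=\int\big(\Psi_t(t,Y)+\phi X_t\big)\,dm,\qquad R(t)=\int\phi X_{tt}\,dm .
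\]
By \eqref{eq:proj} at time $t'$, and its equality case at time $t$,
\[
\int\phi(t)\big(Y(t')-Y(t)\big)\,dm\ge\int\phi(t)\big(X(t')-X(t)\big)\,dm.
\]
The convexity of $\Psi$ and Taylor's formula for $X$ in $L^1(dm)$ now give
\[
\Phi(t')\ge\Phi(t)+(t'-t)B(t)+\tfrac12(t'-t)^2R(t)+o(|t'-t|^2),
\]
uniformly in $t$ and $\lambda$. Adding the same inequality with $t$ and $t'$ exchanged, we find
\begin{equation}\label{eq:B}
B(t')-B(t)\ge\tfrac12(t'-t)\big(R(t)+R(t')\big)+o(t'-t),\qquad t'>t .
\end{equation}

\emph{Step 5: averaging.} Take $\lambda=e^{L+s}$, and denote by a bar the average over $s\in[0,L]$ with respect to $3L^{-3}s^2\,ds$. Integration by parts gives $R=\int\phi_z\Pi\,dz$. So by \eqref{eq:Yz}, $\bar R=\int w\Pi\,dz$, where
\[
w=3L^{-3}\int_0^\theta s^2\,\Psi_{zz}(t,Y_\lambda)(1-\lambda\rho)\,ds,\qquad \theta=\min\big(L,(\log\Lambda-L)_+\big).
\]
The function $w$ is locally Lipschitz in $z$, satisfies $0\le w\le A$, and vanishes unless $\rho\le e^{-L}$.

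By \eqref{eq:XY} and the hypothesis on $\Psi_{zzz}$, the value $\Psi_{zz}(t,Y_\lambda)$ is within a factor $e^{\sM}$ of $\Psi_{zz}=\Psi_{zz}(t,z)$. For $0\le s<\theta$ we have $\lambda\rho\le\lambda/\Lambda\le e^{s-\theta}$. Consequently
\[
w\gtrsim\Psi_{zz}\frac{\theta^4}{L^3(1+\theta)},\qquad
|w_z|\lesssim\Psi_{zz}\frac{\theta^2}{L^3}\Big(|\partial_z\log\Lambda|+\frac{|\rho_z|}\rho\Big)+e^{-2L}w .
\]
The three terms in the second bound come from differentiating $\theta$, $1-\lambda\rho$ and $\Psi_{zz}(t,Y_\lambda)$, respectively. Since $1+\theta\le2L$, \eqref{eq:lowdens} and \eqref{eq:Lambda} yield
\[
\int_{\{w>0\}}\frac{\rho\,w_z^2}w\,dz\lesssim AL^{-2}(1+K).
\]
By \eqref{eq:slice}, $\Pi\ge\rho_z^2/\rho-\rho_{zz}-P$. Also $w_z=0$ almost everywhere on $\{w=0\}$. Completing the square and using \eqref{eq:lowdens},
\begin{align*}
\bar R&\ge\int\Big(\frac{w\rho_z^2}\rho+w_z\rho_z-wP\Big)dz\\
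&\ge-\int_{\{w>0\}}\Big(\frac{\rho\,w_z^2}{4w}+A|P|\Big)dz\ge-CAL^{-2}(1+K).
\end{align*}
Average \eqref{eq:B} and sum it over fine partitions. Since $K$ is continuous, this shows that $\bar B'\ge-CAL^{-2}(1+K)$ in the sense of distributions.

Finally, let $\cA=\int(\Psi_t(t,X)+\Psi_z(t,X)X_t)\,dm$. Then $\cA'=S_\Psi$ by \eqref{eq:S}, while \eqref{eq:XY} gives
\[
|\cA-\bar B|\le Ae^{2L}\sM(\sM+\|j\|_{L^1})\lesssim Ae^{2L}(1+K)^{1/2}.
\]
Writing $\int\eta S_\Psi=-\int\eta'\bar B-\int\eta'(\cA-\bar B)$ and letting $\eps\to0$ proves \eqref{eq:stress}.
\end{proof}

\section{The asymptotic velocity distribution}\label{sec:velocity}

\begin{proposition}\label{prop:avg}
Every global solution of \eqref{eq:foc} satisfies \eqref{eq:avg}, and
\[
\limsup_{T\to\infty}\frac1T\int_0^TK\,dt\le2d\,\sE .
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:stress} with $\Psi=R^2\ang{z/R}$ and $A=1$, and let $R\to\infty$. Then $S_\Psi\to\int(4k-P)\,dz$, boundedly on compact time intervals. For \eqref{eq:foc} we have $P=\frac4{d+1}\int|u|^rdx'$. The sum of these limits over the $d$ coordinate directions is therefore
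\[
4K-\frac{4d}{d+1}\int|u|^r\,dx=\frac4{d-1}(2d\,\sE-K).
\]
Take $\eta=\zeta^2$ with $\zeta\in C_c^\infty((0,\infty))$, and apply Young's inequality to the last term of \eqref{eq:stress}. We get
\[
\int\zeta^2\big(K-2d\,\sE-CL^{-2}(1+K)\big)\,dt\le CL^2e^{4L}\int|\zeta'|^2\,dt .
\]
Fixing a large $L$ and translating a fixed $\zeta$ proves \eqref{eq:avg}. For the second claim, take $\zeta=1$ on $[1,T]$ with $\int|\zeta'|^2=O(1)$ and $\int\zeta^2=T+O(1)$. Let $T\to\infty$ and then $L\to\infty$.
\end{proof}

From here until the last subsection, $u$ is a solution as in Theorem~\ref{thm:general}. Constants may depend on $u$ unless we say otherwise.

\begin{proposition}\label{prop:mu}
As $t\to\infty$, $\mu_t$ converges weakly to a measure $\mu$ of total mass $\sM$.
\end{proposition}

\begin{proof}
The family is tight, and a finite measure is determined by its one-dimensional marginals. So it suffices to show, for each $e$ and each real $g\in C_c^\infty(\R)$, that $m_g(t)=\int g(z/t)\rho\,dz$ converges.

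Let $H$ be either $C_1\ang y$ or $C_1\ang y+g(y)$, where $C_1$ is so large that $H''$ is comparable to $\ang y^{-3}$. Then $|H'''|\lesssim H''$. For large $T$, Proposition~\ref{prop:stress} applies to $\Psi=tH(z/t)$ on $[T,4T]$, with $A=O(1/T)$ and $L=\frac14\log T$.

Fix $0<\delta<1$ and a nonnegative $\psi\in C_c^\infty((1,1+\delta))$ of integral one. Put
\[
\alpha_H(T)=\int\cA_H(Ts)\psi(s)\,ds .
\]
This is bounded, since $|\cA_H|\lesssim1+K$. For $T\le T'\le2T$ we have $\alpha_H(T')-\alpha_H(T)=\int\eta S_\Psi\,dt$, where $\eta(t)=\int_{t/T'}^{t/T}\psi$. This function is supported in $[T,4T]$, with $0\le\eta\le1$ and $|\eta'|\lesssim1/T$. By \eqref{eq:stress} and \eqref{eq:avg},
\[
\alpha_H(T')-\alpha_H(T)\ge-C(\log T)^{-2}-CT^{-1/2}.
\]
The errors are summable over dyadic $T$. Hence $\alpha_H(T')\ge\alpha_H(T)-C/\log T$ for all $T'\ge T$, and $\alpha_H$ converges. Subtracting the two choices of $H$ shows that $\alpha_g$ converges.

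Let $\tilde m(T)=\int m_g(Ts)\psi(s)\,ds$. Since $\cA_g=(tm_g)'$, we have $(T\tilde m)'=\alpha_g$, and so $\tilde m$ converges. On the other hand, $|m_g'|\lesssim t^{-1}(1+K)$. Thus $|\tilde m(T)-m_g(T)|\le C(\delta+T^{-1})$, with $C$ independent of $\delta$. As $\delta$ is arbitrary, $m_g$ converges.
\end{proof}

We write $\mu^e$ for the image of $\mu$ under $v\mapsto v\cdot e$.

\section{Strichartz estimate in a conic slab}\label{sec:strich}

\subsection{A linear estimate in a slab}
If we localize \eqref{eq:nls} with a smooth cutoff, the solution in one slab is estimated by the nonlinearity in a larger one. We have no bound on the critical norm there, so the estimate does not close. The next lemma has the \emph{same} slab on both sides. We cut sharply along two hyperplanes on which the time-integrated kinetic energy is small. The resulting boundary sources are too singular at frequencies nearly tangent to the hyperplanes, and we cancel that part by a reflection of Robin type.

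\begin{lemma}\label{lem:slab}
Let $z_0\in\R$, $\ell\ge1$, and let $I=[t_0,t_1]$ have length at most $\ell$. Suppose that $w\in C(I;H^1)$ solves $(i\partial_t+\Delta)w=G$ with $G\in C(I;L^{r'})$, and that $w(t_0)=0$ on $\{|z-z_0|\le2\ell\}$. Then there is a slab $\Sigma=\{z_-<z<z_+\}$, with $\ell<\pm(z_\pm-z_0)<2\ell$, such that
\[
\|w(t)\|_{L^r(\Sigma)}\le R(t)+C\int_{t_0}^t(t-s)^{-\beta}\|G(s)\|_{L^{r'}(\Sigma)}\,ds\quad\text{for a.e. }t\in I,
\]
where $\|R\|_{L^q(I)}\le C\ell^{-1/2}\|w\|_{L^2(I;H^1)}$ for $q\in\{a,b\}$. The constant $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Write $\xi=(\xi_1,\xi')$ for the variable dual to $(z,x')$, and put
\[
\mathsf b(\xi)=\frac{i\xi_1}{\ang{\xi'}-i\xi_1},\qquad \mathsf m(\xi)=1-\frac{2\ang{\xi'}}{\ang{\xi'}-i\xi_1},\qquad \kappa=\ell^{-1/2}\|w\|_{L^2(I;H^1)}.
\]

\emph{Step 1: sources on a hyperplane.} Let $g\in L^2_{t,x'}$ have spacetime Fourier transform $\tilde g$, and let $z_1\in\R$. We have $\ang\xi|\mathsf b(\xi)|^2=\xi_1^2/\ang\xi\le|\xi_1|$. As in the local smoothing estimate of \cite{KPV}, the change of variable $\xi_1\mapsto|\xi|^2$ on each half-line gives
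\[
\Big\|\int e^{-is\Delta}\mathsf b(D)\big(\delta_{z_1}\otimes g(s)\big)\,ds\Big\|_{H^{1/2}}^2\lesssim\int|\xi_1|\,|\tilde g(-|\xi|^2,\xi')|^2\,d\xi\lesssim\|g\|_{L^2}^2 .
\]
Combine this with \eqref{eq:strich}. Since $q>2$, the Christ--Kiselev lemma \cite{CK} allows us to restrict the integral to $s<t$; to apply it, insert a frequency cutoff and remove it afterwards. Thus
\begin{equation}\label{eq:layer}
\Big\|\int_{t_0}^te^{i(t-s)\Delta}\mathsf b(D)\big(\delta_{z_1}\otimes g(s)\big)\,ds\Big\|_{L^q_tL^r_x}\lesssim\|g\|_{L^2_{t,x'}}.
\end{equation}
By Minkowski's inequality, a source $\mathsf b(D)h$ likewise contributes $O(\|h\|_{L^1_zL^2_{t,x'}})$.

\emph{Step 2: a sharp cutoff.} Regard $(w,\partial_zw)$ as a square integrable function of $z$ with values in $L^2_tH^1_{x'}\times L^2_{t,x'}$. Choose $z_\pm$ in the stated ranges to be Lebesgue points of this function at which its norm is $O(\kappa)$. Let $\chi(z)$ be a smooth cutoff at scale $\ell$ with values in $[0,1]$, equal to $1$ for $z\le z_0-\ell/2$ and to $0$ for $z\ge z_0+\ell/2$. We estimate $\chi w$ on $\Sigma$. The same argument at $z_+$ handles $(1-\chi)w$.

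Translate so that $z_-=0$, and let $g_0,g_1$ be the values of $w,\partial_zw$ at $z=0$. Then $w_1=\one_\Sigma\chi w$ belongs to $C(I;L^2)$, vanishes at $t_0$, and satisfies
\begin{equation}\label{eq:jump}
(i\partial_t+\Delta)w_1=\one_\Sigma\chi G+2\partial_z(\chi'w)-\chi''w+\delta_0\otimes g_1+\delta_0'\otimes g_0 .
\end{equation}
To see this, approximate $\one_{\{z>0\}}$ by piecewise linear functions $\vartheta$, use $[\Delta,\vartheta]w=\vartheta'\partial_zw+\partial_z(\vartheta'w)$, and pass to the limit at the Lebesgue point.

\emph{Step 3: reflection.} Let $\mathcal R$ be the reflection $z\mapsto-z$, and let $E=1+\mathsf m(D)\mathcal R$. This operator commutes with $\Delta$. It is bounded on each $H^s$, and on $L^r$ and $L^{r'}$ by the Marcinkiewicz multiplier theorem. After Fourier transformation in $x'$, $1-\mathsf m(D)$ is convolution with $2\ang{\xi'}e^{\ang{\xi'}z}\one_{\{z<0\}}$. So $\mathsf m(D)$ preserves support in $\{z\le0\}$, and $Ew_1=\chi w$ on $\Sigma$.

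Since $1+\mathsf m=-2\mathsf b$ and $i\xi_1(1-\mathsf m)=2\ang{\xi'}\mathsf b$, we have
\[
E(\delta_0\otimes g_1+\delta_0'\otimes g_0)=2\,\mathsf b(D)\big(\delta_0\otimes(\ang{D'}g_0-g_1)\big).
\]
Apply $E$ to \eqref{eq:jump} and use Duhamel's formula. By \eqref{eq:layer}, the boundary terms contribute $O(\kappa)$ to $Ew_1$ in $L^q_tL^r_x$. Next, $\partial_z(\chi'w)=\mathsf b(D)h$ with $h=(\ang{D'}-\partial_z)(\chi'w)$. This $h$ is supported in a slab of width $\ell$, so $\|h\|_{L^1_zL^2_{t,x'}}\lesssim\kappa$, and it too contributes $O(\kappa)$. The same is true of $\chi''w$, by \eqref{eq:strich} and
\[
\|\chi''w\|_{L^1_tH^1_x}\lesssim\ell^{-2}|I|^{1/2}\|w\|_{L^2_tH^1_x}\le\kappa .
\]
These contributions make up $R$. The dispersive estimate applied to $E(\one_\Sigma\chi G)$ gives the integral term.
\end{proof}

\subsection{The nonlinear estimate}
Fix $e$ and $c\in\R$. For $\delta>0$ put
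\[
\Sigma_\delta(t)=\{|z-ct|\le\delta t\},\qquad \varphi_\delta(t)=\|u(t)\|_{L^r(\Sigma_\delta(t))}.
\]
We call $c$ \emph{regular} for the direction $e$ if $\varphi_\delta\in L^a(1,\infty)\cap L^b(1,\infty)$ for some $\delta>0$. We work on time windows that are short compared with the width of the slab:
\[
\tau(T)=T^{1-\gamma},\qquad I_T=[T,T+2\tau(T)].
\]

Let $t_0$ be large and $I=[t_0,t_0+3\tau(t_0)]$. Let $h$ lie in a fixed bounded subset of $H^1$ and agree with $u(t_0)$ on $\Sigma_{\delta/2}(t_0)$. Apply Lemma~\ref{lem:slab} to $w=u-e^{i(t-t_0)\Delta}h$, with $z_0=ct_0$ and $\ell=\delta t_0/4$. By \eqref{eq:avg}, $\|w\|_{L^2(I;H^1)}^2\lesssim\tau(t_0)$. Since $\tau(t_0)=o(t_0)$, the continuous function $\varphi(t)=\|u(t)\|_{L^r(\Sigma)}$ satisfies $\varphi_{\delta/8}\le\varphi\le\varphi_\delta$ on $I$. We obtain
\begin{equation}\label{eq:basic}
\varphi(t)\le\|e^{i(t-t_0)\Delta}h\|_{L^r}+R(t)+C_0\,\cI(\varphi^p)(t),\qquad \|R\|_{L^a(I)}+\|R\|_{L^b(I)}\lesssim t_0^{-\gamma/2},
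\end{equation}
where $C_0$ depends only on $d$ and $f$.

In particular, given a large $T$, we can choose $t_0\in[T,T+1]$ with $K(t_0)\le\sK$ and take $h=u(t_0)$. Lemma~\ref{lem:weak}(ii) then gives
\begin{equation}\label{eq:basic2}
\varphi(t)\le\varphi_{\rm lin}(t)+C(t-t_0)^{-1/r}+R(t)+C_0\,\cI(\varphi^p)(t),\qquad t\in I_T,\ t\ge t_0+1,
\end{equation}
where $\varphi_{\rm lin}(t)=\|e^{it\Delta}u(0)\|_{L^r}$ belongs to $L^a(\R)\cap L^b(\R)$.

\begin{lemma}\label{lem:small}
For each $\eps>0$ there is $c_\eps>0$, depending only on $\eps,d,f$, with the following property. Fix $\delta,B>0$. If $t_0$ is sufficiently large and
\[
\int_{\Sigma_\delta(t_0)}|\nabla u(t_0)|^2\,dx\le B,\qquad \int_{\Sigma_\delta(t_0)}|u(t_0)|^2\,dx\le c_\eps/B,
\]
then $\|\varphi_{\delta/8}\|_{L^a(t_0,\,t_0+3\tau(t_0))}\le\eps$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Let $h$ be $u(t_0)$ times a cutoff at scale $\delta t_0$ which equals $1$ on $\Sigma_{\delta/2}(t_0)$ and vanishes outside $\Sigma_\delta(t_0)$. For large $t_0$ we have $\|\nabla h\|_{L^2}^2\le3B$, and so $\|h\|_{\dot H^{1/2}}^4\le3c_\eps$. By \eqref{eq:basic}, \eqref{eq:strich} and \eqref{eq:SW}, the quantity $n(t)=\|\varphi\|_{L^a(t_0,t)}$ satisfies
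\[
n\le Cc_\eps^{1/4}+o(1)+Cn^p\quad\text{as }t_0\to\infty,
\]
with $C=C(d,f)$. Since $n$ is continuous and $n(t_0)=0$, the claim follows when $c_\eps$ is small enough.
\end{proof}

\begin{lemma}\label{lem:sum}
There is $\eps_1=\eps_1(d,f)>0$ such that, if $\|\varphi_\delta\|_{L^a(I_T)}\le\eps_1$ for some $\delta$ and all large $T$, then $c$ is regular.
\end{lemma}

\begin{proof}
Let $q\in\{a,b\}$ and $\tau=\tau(T)$. Multiply \eqref{eq:basic2} by $\omega=(t-t_0)^\gamma$, and take the $L^q$ norm of $\omega\varphi$ over $[t_0,T+2\tau]$. The first unit interval contributes at most $\eps_1$. The function $s^{\gamma-1/r}$ lies in $L^q(1,\infty)$, because $1/r-\gamma>1/b$. By \eqref{eq:SW}, the last term can be absorbed if $\eps_1$ is small. Hence
\[
\|\omega\varphi\|_{L^q}\lesssim1+\tau^\gamma\big(\|\varphi_{\rm lin}\|_{L^q(I_T)}+T^{-\gamma/2}\big).
\]
On the second half of $I_T$ we have $\omega\gtrsim\tau^\gamma\ge T^{\gamma/2}$. Therefore
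\[
\int_{T+\tau}^{T+2\tau}\varphi_{\delta/8}^q\,dt\lesssim T^{-\gamma q/2}+\int_{I_T}\varphi_{\rm lin}^q\,dt .
\]
Sum this over a sequence $T_{i+1}=T_i+\tau(T_i)/2$ with $T_0$ large. The intervals $I_{T_i}$ have bounded overlap, and their second halves cover a half-line. Each dyadic interval $[S,2S]$ contains $O(S^\gamma)$ of the $T_i$. Since $q>2$, the sum converges.
\end{proof}

\begin{proposition}\label{prop:regular}
Let $m_0=c_{\eps_1}/\sK$. If $\mu^e(\{c\})<m_0$, then $c$ is regular for the direction $e$.
\end{proposition}

\begin{proof}
Choose $\delta$ with $\mu^e([c-\delta,c+\delta])<m_0$. By Proposition~\ref{prop:mu}, the mass in $\Sigma_\delta(t)$ is less than $m_0$ for all large $t$. Given a large $T$, pick $t_0\in[T-1,T]$ with $K(t_0)\le\sK$. Lemma~\ref{lem:small} with $B=\sK$ gives $\|\varphi_{\delta/8}\|_{L^a(I_T)}\le\eps_1$. Now apply Lemma~\ref{lem:sum}.
\end{proof}

\section{Scattering in longitudinal slabs}\label{sec:scat}

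\begin{proposition}\label{prop:scat}
Let $c$ be regular, with $\varphi_\delta\in L^a\cap L^b$. Then for every real $\chi\in C_c^\infty((c-\delta,c+\delta))$,
\[
\|\chi(z/t)(u(t)-e^{it\Delta}u_+)\|_{L^2}\longrightarrow0 .
\]
In particular $\mu^e(\{c\})=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: propagation estimates.} Choose $H$ with $0\le H''\in C_c^\infty((c-\delta,c+\delta))$ and $H''=1$ on $\supp\chi$. The last two terms of \eqref{eq:AH} are $O(t^{-1}\varphi_\delta^r)$ and $O(t^{-2}(1+K))$. Both are integrable on $(1,\infty)$, the first because $\varphi_\delta^r\in L^2$. Also $\cA_H$ is bounded along a sequence of times tending to infinity. Hence
\begin{equation}\label{eq:prop}
\int_1^\infty\!\!\int H''(y)|Ju|^2\,dx\,\frac{dt}t<\infty .
\end{equation}
The same identity for a free wave $v=e^{it\Delta}h$ gives
\begin{equation}\label{eq:propfree}
\int_1^\infty\!\!\int H''(y)|Jv|^2\,dx\,\frac{dt}t\lesssim\|h\|_{H^1}^2 .
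\end{equation}

\emph{Step 2: convergence in $H^{-1}$.} Let $\mathbf D=\partial_t+i[-\Delta,\,\cdot\,]$ be the free Heisenberg derivative, and set $\Gamma=\mathbf D(t\chi(y))$. Direct calculation, as for \eqref{eq:AH}, gives
\[
\Gamma=\chi(y)+\chi'(y)J-it^{-1}\chi''(y),\qquad \mathbf D\Gamma=t^{-1}J\chi''(y)J-t^{-3}\chi''''(y).
\]
So for Schwartz $h$,
\[
\frac d{dt}\ang{u,\Gamma v}=t^{-1}\ang{\chi''Ju,Jv}-t^{-3}\ang{\chi''''u,v}-i\ang{G(u),\Gamma v}.
\]
We claim that the integral of the right side over $[T,T']$ is $o(1)\|h\|_{H^1}$ as $T\to\infty$, uniformly in $h$ and $T'\ge T$. For the first term this follows from \eqref{eq:prop}, \eqref{eq:propfree} and Cauchy--Schwarz. For the second it is clear. In the third, $\Gamma v$ is supported in $\Sigma_\delta(t)$ and $\|\Gamma v\|_{L^{q_0}_tL^r_x}\lesssim\|h\|_{H^1}$. As $b=pq_0'$, this term contributes $O(\|\varphi_\delta\|_{L^b(T,\infty)}^p\|h\|_{H^1})$. This proves the claim. Since $\Gamma$ is symmetric, $e^{-it\Delta}\Gamma u(t)$ converges in $H^{-1}$.

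\emph{Step 3: convergence in $L^2$.} Put $U(t)=e^{-it\Delta}\chi(y)u(t)$. By \eqref{eq:freevel} and Lemma~\ref{lem:weak}(i), $U(t)$ converges weakly to $\chi(2D_z)u_+$.

By \eqref{eq:avg}, \eqref{eq:prop} and Chebyshev's inequality on dyadic intervals, there are times $t_i\to\infty$ with $K(t_i)$ bounded and $\|\chi'Ju(t_i)\|_{L^2}\to0$. Then $U(t_i)$ is bounded in $H^1$ and, by Step 2, converges in $H^{-1}$. It therefore converges in $L^2$, necessarily to $\chi(2D_z)u_+$.

By Proposition~\ref{prop:mu}, $\|U(t)\|_{L^2}$ has a limit as $t\to\infty$ through \emph{all} times. This limit must be $\|\chi(2D_z)u_+\|_{L^2}$, so the weak convergence of $U(t)$ is strong. Together with \eqref{eq:freevel}, this proves the first assertion. It also gives $\int\chi^2\,d\mu^e=\|\chi(2D_z)u_+\|_{L^2}^2$, which implies the second.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{The exceptional velocities}
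Let $v_1,\dots,v_N$ be the finitely many points with $M_n:=\mu(\{v_n\})\ge m_0$, and let $v$ be any other point of $\R^d$. By Fubini's theorem, the mean of $\mu^e(\{v\cdot e\})$ over unit vectors $e$ equals $\mu(\{v\})$. So $\mu^e(\{v\cdot e\})<m_0$ for some $e$. By Propositions~\ref{prop:regular} and \ref{prop:scat}, $v$ has a neighbourhood $\Omega$ such that
\[
\int_{x/t\in\Omega}|u(t)-e^{it\Delta}u_+|^2\,dx\to0 .
\]
The same then holds for every compact $\Omega$ avoiding the $v_n$. The mass at large $|x|/t$ is small for both $u$ and the free wave, by Lemma~\ref{lem:weak}(iii) and \eqref{eq:freevel}. Thus $u$ scatters outside $v_1,\dots,v_N$.

By \eqref{eq:freevel}, the velocity distribution of $e^{it\Delta}u_+$ tends to an absolutely continuous measure $\nu$ of mass $\|u_+\|_{L^2}^2$. We have just shown that $\mu=\nu$ away from the $v_n$, so
\begin{equation}\label{eq:mu}
\mu=\nu+\sum_nM_n\delta_{v_n}.
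\end{equation}
This gives \eqref{eq:massid}. In the cone $|x-v_nt|\le\eps t$, as $t\to\infty$ and then $\eps\to0$, the mass of $u$ tends to $M_n$ and that of the free wave to zero. This gives \eqref{eq:main}.

\subsection{Counting the velocities}
Choose $e$ so that the numbers $v_n\cdot e$ are distinct. By \eqref{eq:mu} and Propositions~\ref{prop:regular} and \ref{prop:scat}, these are exactly the values that are not regular. The next lemma says that the solution cannot disperse near one of them, even temporarily.

\begin{lemma}\label{lem:persist}
There is $\eps_2=\eps_2(d,f)>0$ with the following property. Let $c=v_n\cdot e$, and suppose that all other points of $[c-\delta,c+\delta]$ are regular. Then there is $\tau_0$ such that $\|\varphi_\delta\|_{L^a(T,T+\tau_0)}>\eps_2$ for all large $T$.
\end{lemma}

\begin{proof}
By compactness, the norm of $u(t)$ in $L^r(\Sigma_\delta(t)\setminus\Sigma_{\delta/8}(t))$ belongs to $L^a(1,\infty)$. After adding this norm to $\varphi_{\rm lin}$, the inequality \eqref{eq:basic2} holds with $\varphi_\delta$ in place of $\varphi$ on both sides.

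Let $\tau_0\ge2$, and suppose that $\|\varphi_\delta\|_{L^a(T,T+\tau_0)}\le\eps_2$ for some large $T$. For $T+\tau_0\le t\le T+2\tau(T)$, the quantity $\mathsf n(t)=\|\varphi_\delta\|_{L^a(T+\tau_0,t)}$ satisfies
\[
\mathsf n\le o(1)+C\tau_0^{-1/a}+C_1(\eps_2+\mathsf n)^p\quad\text{as }T\to\infty,
\]
by \eqref{eq:SW}, where $C_1=C_1(d,f)$. Choose $\eps_2\le\eps_1/4$ with $C_1(2\eps_2)^p\le\eps_2/4$, and then $\tau_0$ with $C\tau_0^{-1/a}\le\eps_2/4$. By continuity, $\mathsf n\le\eps_2$ throughout.

Thus $\|\varphi_\delta\|_{L^a(I_T)}\le2\eps_2$, and our supposition holds again with $T+\tau_0$ in place of $T$. By induction, the bound $2\eps_2$ holds on every window $I_{T+i\tau_0}$, $i\ge0$. Each $I_{T'}$ with $T'\ge T$ is covered by two of these windows. Lemma~\ref{lem:sum} then shows that $c$ is regular, a contradiction.\end{proof}

Take $\delta$ so small that the intervals $[v_n\cdot e-\delta,v_n\cdot e+\delta]$ are disjoint, and the $n$th has $\mu^e$-measure less than $2M_n$. We claim that for each $n$ and all large $t$,
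\begin{equation}\label{eq:lower}
\int_{|z-(v_n\cdot e)t|\le\delta t}|\nabla u(t)|^2\,dx>\frac{c_{\eps_2}}{2M_n}.
\end{equation}
If this failed at a large time $t$, Lemma~\ref{lem:small} with $B=c_{\eps_2}/(2M_n)$ would give $\|\varphi_{\delta/8}\|_{L^a(t,t+3\tau(t))}\le\eps_2$. This contradicts Lemma~\ref{lem:persist}, applied with $\delta/8$. Summing \eqref{eq:lower} over the disjoint slabs proves \eqref{eq:count}, and completes the proof of Theorem~\ref{thm:general}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Let $u$ be a global solution of \eqref{eq:foc}. By Proposition~\ref{prop:avg}, it satisfies \eqref{eq:avg} and $\liminf_{t\to\infty}K(t)\le2d\,\sE$. Theorem~\ref{thm:general} gives \eqref{eq:main}, \eqref{eq:massid} and $\sum_nM_n^{-1}\le C_d\,\sE$. Finally,
\[
N^2\le\Big(\sum_nM_n\Big)\Big(\sum_nM_n^{-1}\Big)\le C_d\,\sM\sE
\]
by the Cauchy--Schwarz inequality. \qed

\end{document}
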